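\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title[Levi-flat hypersurfaces with boundary of arbitrary genus]
{On Levi-flat hypersurfaces with prescribed boundary of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Bedford--Klingenberg filling theorem from spheres to surfaces of
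arbitrary genus. Let $D$ be a strictly pseudoconvex domain in a Stein surface and
let $S$ be the boundary of a compact irreducible $3$-manifold $X\subset\p D$.
Assume that $\pi_1(X)$ injects into $\pi_1(\ov D)$, or merely into
$\pi_1(V\cap\ov D)$ for some Stein neighbourhood $V$ of $X$. We prove that $S$
bounds an embedded topological hypersurface, foliated by holomorphic curves, with
no singular points. It is the boundary in $D$ of the envelope of holomorphy of
$X\setminus S$. Nothing is assumed about the complex points of $S$, and the leaves
may be dense. It follows that analytic discs with homotopically essential boundary
are the only obstruction to solving the boundary problem. It also follows that in
a family of parallel unknotted tori of the unit sphere of $\C^2$ all members but at
most one bound a Levi-flat hypersurface. The exception can occur.
\end{abstract}

\maketitle

\section{Introduction}

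Which compact real submanifolds $S$ of codimension $2$ are boundaries of Levi-flat
hypersurfaces? In $\C^2$ the question goes back to Bishop \cite{Bi}, who attached a
family of analytic discs to $S$ near an elliptic complex point. Bedford and Gaveau
\cite{BeG} continued such families globally. After the work of Gromov \cite{Gr},
Eliashberg \cite{El}, Bedford--Klingenberg \cite{BeK} and Kruzhilin \cite{Kr}, one
knows that a generic \emph{sphere} in a strictly pseudoconvex boundary bounds a
Levi-flat ball. Filling by discs can fail without the convexity assumption
\cite{FoM}. In $\C^n$, $n\ge3$, Dolbeault, Tomassini and Zaitsev \cite{DTZ} found
necessary compatibility conditions and gave a solution for boundaries with elliptic
complex points. Its smoothness in the pseudoconvex case is due to Fang, Huang, Yin
and Zhou \cite{FHYZ}. There too $S$ is a sphere, and the solution is a family of
compact leaves joining two elliptic points.

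In this paper we work in complex dimension $2$ and allow $S$ to have any genus.
Continuation of compact leaves is then not available: there may be no elliptic point
to start from, and the solution need not have a single closed leaf.

\begin{Exa}
Let $\B\subset\C^2$ be the unit ball and $S\subset\p\B$ the union of the tori
$|w|=a$ and $|w|=b$, where $0<a<b<1$. For suitable $\lambda,c>0$ it bounds the
Levi-flat hypersurface $\B\cap\{|z||w|^\lambda=c\}$. If $\lambda$ is irrational,
every leaf is dense.
\end{Exa}

Beyond spheres, the existence theorems known to us concern surfaces in special
position, such as tori fibered over a circle \cite{Fo} and graphs over the boundary
of a domain in $\C\times\R$ \cite{Sh,ChS}. The closest work is that of Duval and
Gayet \cite{DuG} on generic unknotted totally real tori in $\p\B$. They lift the
torus to a cylinder in a covering, approximate the cylinder by spheres, and obtain
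attached discs or annuli from the fillings of these spheres. They remark (at the end
of the preprint version) that the limit resembles a Levi-flat hypersurface, and leave
its regularity open. We take from them the idea of filling spheres in a covering.

As in the case of continuous graphs, we require only continuity in the direction
transversal to the leaves.

\begin{Def}
A \emph{Levi-flat hypersurface} in a domain $D$ of a complex surface is a closed,
locally flat topological hypersurface $M\subset D$ which, near each of its points,
is a disjoint union of holomorphic graphs depending continuously on one real
parameter. The graphs piece together into the \emph{leaves} of $M$. A surface
$S\subset\p D$ \emph{bounds} $M$ if $\ov M\setminus M=S$.
\end{Def}

Thus neither self-intersections nor singular leaves are allowed. Throughout, $D$ is
a relatively compact, strictly pseudoconvex domain with smooth boundary in a Stein
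surface, and $X\subset\p D$ is a compact connected $3$-dimensional submanifold with
nonempty smooth boundary $S$. Smooth means $C^\infty$. Recall that $X$ is
\emph{irreducible} if every smooth $2$-sphere in $X$ bounds a ball in $X$. This holds
for handlebodies, and it is automatic if $\p D$ is a $3$-sphere and $S$ is connected.
Our main result is:

\begin{Thm}\label{main}
Assume that
\begin{enumerate}
\item[(i)] $X$ is irreducible;
\item[(ii)] for some Stein open set $V\supset X$, the homomorphism
$\pi_1(X)\to\pi_1(V\cap\ov D)$ is injective.
\end{enumerate}
Then $S$ bounds a Levi-flat hypersurface $M\subset D$.
\end{Thm}

There is no assumption of genericity, and none on the complex points of $S$. One may
take for $V$ the whole Stein surface, and then the hypotheses depend only on the
isotopy class of $X$. Up to an arbitrarily small shrinking of $X$, condition (ii) is
necessary for the existence of a solution parallel to $X$ (Remark~\ref{necessary}).
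It cannot be omitted from the theorem (Example~\ref{cone}).

The solution can be described more precisely.

\begin{Thm}\label{precise}
Under the assumptions of Theorem~\ref{main}, let $U\subset D$ be the envelope of
holomorphy of $X\setminus S$. Then one can take $M=\p U\cap D$, and:
\begin{enumerate}
\item[(i)] near each point of $M$, the domain $U$ occupies exactly one side of $M$;
\item[(ii)] in a covering of a neighbourhood of $\ov U$ with group $\pi_1(X)$, the
leaves lift to holomorphic discs which are closed in the preimage of $M$ and have
locally uniformly bounded areas;
\item[(iii)] every leaf accumulates on $S$, and its fundamental group injects into
$\pi_1(V\cap\ov D)$.
\end{enumerate}
\end{Thm}

Together with a theorem of J\"oricke \cite{J}, Theorem~\ref{main} gives an
alternative in which (ii) does not appear.

\begin{Thm}\label{alternative}
Let $X$ be irreducible. Then either $S$ bounds a Levi-flat hypersurface in $D$, or
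there are immersed analytic discs in $D$ whose boundaries lie arbitrarily close to
$X$ and represent nontrivial elements of $\pi_1(X)$.
\end{Thm}

Here are some cases in which (ii) can be verified. Suppose that $D$ has a strictly
plurisubharmonic defining Morse function without critical points of index $2$. Then
$\p D$ is a connected sum of $g$ copies of $S^1\times S^2$, and we call $D$ a
\emph{Stein handlebody of genus $g$}. The ball has genus $0$.

\begin{Cor}\label{cases}
\begin{enumerate}
\item[(a)] If $D$ is a Stein handlebody of genus $g$, every smooth Heegaard surface
of genus $g$ in $\p D$ bounds a Levi-flat hypersurface.
\item[(b)] Let $A\subset\C^2$ be a closed complex curve. If
$X\subset\p\B\setminus A$ is irreducible and $\pi_1(X)$ injects into
$\pi_1(\ov\B\setminus A)$, then $S$ bounds a Levi-flat hypersurface. This applies to
every solid torus, knotted or not, whose core has nonzero linking number with $A$.
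\item[(c)] Let $T\times(-1,1)\subset\p\B$ be a tubular neighbourhood of a smooth
unknotted torus. Then $T\times\{t\}$ bounds a Levi-flat hypersurface for all $t$ with
at most one exception.
\end{enumerate}
\end{Cor}

The proof runs as follows. In Sections 2 and 3 we pass to a covering in which $X$ is
exhausted by balls, fill their boundary spheres, and show that the fillings converge
as sets. The main difficulty is that the spheres become arbitrarily large, so that
Stokes' formula gives no bound for the areas of the discs. We replace it by a count:
a disc of the filling meets a fixed analytic disc at most half as often as the sphere
does (Lemma~\ref{count}). In Section 4 this yields local area bounds, and shows that
the limit leaves have multiplicity one and are therefore smooth. In Section 5 we
exclude folding of the fillings in the limit and conclude that the leaves form a
hypersurface. Section 6 contains the proofs of Theorem~\ref{alternative} and
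Corollary~\ref{cases}.

We do not prove that $M$ is differentiable across the leaves or that $\ov M$ is a
manifold with boundary along $S$. The structure of $\p U$ when (ii) fails also
remains open.

\section{Envelopes of holomorphy and coverings}

\subsection{Known results}
An open subset of a Stein surface is called pseudoconvex if it is locally
pseudoconvex or, equivalently, Stein. This property is preserved by increasing unions
and by interiors of arbitrary intersections. A \emph{one-sided neighbourhood} of an
open set $G\subset\p D$ is the intersection of $D$ with a neighbourhood of $G$. It is
a \emph{collar} if it is a product $G\times(0,1)$.

The following theorem is due to Stout, Lupacciolu and S{\l}odkowski; see
\cite{Lu,Sl1} and \cite[Chapter 5]{St}.

\begin{Thm}\label{envelope}
Let $G\subset\p D$ be open and connected, and let $U(G)$ be the complement in $D$ of
the $\mathcal O(\ov D)$-convex hull of $\p D\setminus G$. Then $U(G)$ is a
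pseudoconvex domain, and it is the envelope of holomorphy of every sufficiently thin
collar of $G$.
\end{Thm}

We call $U(G)$ the envelope of holomorphy of $G$, and put $U=U(X\setminus S)$. Two
general properties of envelopes will be used. First, $U(G)$ is contained in every
pseudoconvex open set that contains a one-sided neighbourhood of $G$. Second,
$\pi_1(G)\to\pi_1(U(G)\cup G)$ is surjective \cite{R}.

We use the filling theorem in the following form; see \cite{BeK}, and also
\cite[Theorem 1.1]{GaS} and \cite[\S1]{DuG}.

\begin{Thm}[Bedford--Klingenberg]\label{BK}
Let $\Sigma$ be a smooth $2$-sphere in the boundary of a relatively compact strictly
pseudoconvex domain $\Omega$ of a Stein surface. After an arbitrarily $C^2$-small
perturbation of the pair $(\Omega,\Sigma)$, the sphere has finitely many complex
points, and there is a Levi-flat hypersurface $B\subset\Omega$ of class $C^1$ such
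that:
\begin{enumerate}
\item[(a)] $B$ is an open $3$-ball, and its leaves are holomorphic discs properly
embedded in $\Omega$;
\item[(b)] $\ov B=B\cup\Sigma$, and this is a $C^1$ submanifold with boundary near
the totally real points of $\Sigma$;
\item[(c)] $B$ lies in every pseudoconvex open set containing $\Sigma$.
\end{enumerate}
\end{Thm}

\subsection{Reduction to a covering}
An \emph{enlargement} of $X$ is an open set $G\subset\p D$ obtained by attaching to
$X$ a product $S\times[0,1)$.

\begin{Lem}\label{criterion}
For every connected open $G\subset\p D$ there is a Stein open set $V_G$ with
$V_G\cap\ov D=U(G)\cup G$. Condition {\rm(ii)} of Theorem~\ref{main} holds if and only
if $\pi_1(G)\to\pi_1(U(G)\cup G)$ is an isomorphism for some enlargement $G$ of $X$.
\end{Lem}

\begin{proof}
Push $\p D$ slightly outwards along $G$, keeping $\p D\setminus G$ fixed, to obtain a
strictly pseudoconvex domain $D^+\supset D\cup G$. Put
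$V_G=U(G)\cup(D^+\setminus D)$. Its boundary in $D^+$ is $\p U(G)\cap D$, so $V_G$ is
locally pseudoconvex in $D^+$, hence Stein. This also proves the ``if'' part. If (ii)
holds, take an enlargement $G\subset V$. Then $U(G)\cup G\subset V\cap\ov D$, so the
surjection in question is injective.
\end{proof}

\begin{Lem}\label{reduction}
In proving Theorems \ref{main} and \ref{precise} we may assume that
$\ov D\subset V$, and that there is a connected regular covering
$\pi\colon\wt Z\to Z$ of a Stein neighbourhood $Z$ of $\ov D$ such that
$\pi^{-1}(X)$ is the universal covering of $X$.
\end{Lem}

\begin{proof}
Take an enlargement $G\subset V$ as above, a strictly plurisubharmonic defining
function $\rho$ of $D$, which we may assume defined on $V_G$, and a smooth strictly
plurisubharmonic exhaustion $\psi$ of $V_G$. Let $\rho'$ be a regularized maximum of
$\rho$ and $\psi-c$. For large $c$ we have $\rho'=\rho$ near $X$, and for almost all
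$c$ zero is a regular value of $\rho'$. Replace $D$ by the component $D'$ of
$\{\rho'<0\}$ adjacent to $X$. This does not change $U$. Let $Z$ be the corresponding
component of $\{\rho'<\eps\}$, with $\eps$ small. The homomorphism
\[
\pi_1(Z)=\pi_1(\ov{D'})\to\pi_1(U(G)\cup G)\cong\pi_1(X)
\]
is a left inverse of $\pi_1(X)\to\pi_1(Z)$. Its kernel defines the covering.
\end{proof}

We make these assumptions in Sections 3--5. Preimages under $\pi$ are marked with a
tilde, and lifted functions keep their names. Being a covering of a Stein manifold,
$\wt Z$ is Stein. We write $D=\{\rho<0\}$, with $\rho$ strictly plurisubharmonic on
$Z$, and $X=\{\rho=0,\ \phi\le0\}$, with $d\rho\wedge d\phi\ne0$ on $S$.

Let $E$ be the compact set of complex points of $S$. It has zero area in $S$. Indeed,
$E$ is the zero set of $\alpha|_S$, where $\alpha$ is a contact form of $\p D$, and
$d\alpha|_S\ne0$ at the points of $E$. So $E$ is locally contained in a smooth curve.

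\section{Approximating spheres and their fillings}

\subsection{The construction}
By Waldhausen's theorem \cite[Theorem 8.1]{Wa}, the universal covering of a compact,
orientable, irreducible $3$-manifold with nonempty boundary is a closed ball with a
closed subset of its boundary removed. Hence each compact subset of $\wt X$ has a
neighbourhood in $\wt X$ which is a smooth closed ball. Take an exhausting sequence
of such balls. Push the $k$-th ball slightly into $\wt X\setminus\wt S$, and then onto
a level $\{\rho=-\eps_k\}$, with $\eps_k>0$ so small that it lands in $\wt U$. Cut
the domain $\{\rho<-\eps_k\}$ down by an exhaustion function of $\wt Z$, far from the
ball, as in the proof of Lemma~\ref{reduction}. Finally apply Theorem~\ref{BK}.

We obtain strictly pseudoconvex domains $D_k\Subset\wt D$, closed balls
$N_k\subset\p D_k\cap\wt U$, and fillings $B_k\subset D_k$ of the spheres
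$\Sigma_k=\p N_k$. On any compact subset of $\wt Z$ we have, for large $k$,
\begin{equation}\label{conv}
D_k=\{\rho_k<0\},\quad N_k=\{\rho_k=0,\ \phi_k\le0\},\quad
(\rho_k,\phi_k)\to(\rho,\phi)\ \text{in }C^2.
\end{equation}

The restriction $H^1(\ov{D_k};\Z_2)\to H^1(\p D_k;\Z_2)$ is injective by the
Lefschetz theorem. It sends the class dual to $B_k$ to the class dual to $\Sigma_k$,
which is zero. So $B_k$ divides $D_k$ into two sides. Let $W_k$ be the side with
$\p W_k=N_k\cup B_k$. It is pseudoconvex, since $B_k$ is Levi-flat. By
Theorem~\ref{BK}(c), $\p W_k\subset\wt U$. As $\wt U$ is pseudoconvex, Hartogs'
theorem gives
\begin{equation}\label{inside}
\ov{W_k}\subset\wt U.
\end{equation}

\subsection{Counting intersections}
Let $\Delta$ be the unit disc.

\begin{Lem}\label{count}
Let $h\colon\ov\Delta\to\wt Z$ be holomorphic, with
$h(\p\Delta)\cap\ov{D_k}=\emptyset$. Suppose that $h$ is transversal to $\Sigma_k$ and
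avoids its complex points. If $L$ is a leaf of $B_k$ and $h$ is transversal to $L$,
then
\[
\#\,h^{-1}(L)\le\tfrac12\,\#\,h^{-1}(\Sigma_k).
\]
\end{Lem}

\begin{proof}
The points where $h$ is not transversal to $B_k$ form a compact set disjoint from
$h^{-1}(L\cup\Sigma_k)$. Make $h$ transversal to $B_k$ by a small $C^1$ perturbation
supported near this set. This changes neither $h^{-1}(L\cup\Sigma_k)$ nor the map near
it. Now $h^{-1}(\ov{B_k})$ is a compact $1$-manifold with boundary
$h^{-1}(\Sigma_k)$. It consists of $\frac12\#h^{-1}(\Sigma_k)$ arcs and some circles.
Orient it as part of the boundary of $h^{-1}(W_k)$.

At a point of $L$ choose a holomorphic function $y$ such that $dy=0$ on the tangent
line of $L$, and $\Im dy>0$ on the vectors pointing into $W_k$. Then $dy$ is
determined up to a positive factor, so $\Re dy$ defines a coorientation of $L$ in
$B_k$. At a point of $h^{-1}(L)$ the function $y\circ h$ is a holomorphic coordinate.
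Hence $\Re y$ increases there along our oriented $1$-manifold. Thus all its crossings
with $L$ are positive.

The leaf $L$ is closed and connected, and $B_k$ is simply connected, so $L$ separates
$B_k$. Consecutive crossings of $L$ by a curve in $B_k$ therefore have opposite signs.
It follows that each arc meets $h^{-1}(L)$ at most once, and no circle meets it.
\end{proof}

\subsection{Local analysis near the boundary}\label{charts}
Let $q\in\p D\setminus E$. Choose holomorphic coordinates centred at $q$ in which
\[
\rho=-\Im w+|z|^2+O(|w|^2+|z||w|+|z|^3).
\]
If $q\in S$, then $S$ is totally real at $q$. After a rotation of $z$ we may assume
that $\phi=c\Im z+O(|w|+|z|^2)$ with $c>0$. Put
\[
Q=\{|z|<r\}\times\Delta_\delta,\qquad\Delta_\delta=\{|w|<\delta\},\qquad
\delta\ll r^2\ll1,
\]
with $\ov Q\cap S=\emptyset$ if $q\notin S$. We fix one such $Q$ for each $q$ and call
its lifts to $\wt Z$ \emph{boundary charts}. The discs on which $w$ is constant are
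called \emph{slices}.

Fix a boundary chart $Q$ and let $k$ be large. By \eqref{conv}, $\rho_k$ is strictly
convex on each slice. It is positive for $|z|=r$, and also for $w$ near $-i\delta/2$.
Suppose that $q\in S$. Then $\Sigma_k$ is totally real in $Q$. On a slice,
$\{\phi_k=0\}$ is a graph over $\Re z$ with bounded first and second derivatives. Since
$\p\rho_k/\p z=O(r)$, the restriction of $\rho_k$ to this graph is a strictly convex
function of $\Re z$. Its minimum decreases strictly as $\Im w$ increases. Let
$P_k\subset\Delta_\delta$ be the open set where the minimum is negative, and put
$P_k=\emptyset$ if $q\notin S$. Then:
\begin{enumerate}
\item[(A)] a slice over $P_k$ meets $\Sigma_k$ transversally in exactly two points,
called left and right according to $\Re z$;
\item[(B)] any other slice meets $\Sigma_k$ in at most one point, and lies in the
closure of the open set of slices that miss $\Sigma_k$.
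\end{enumerate}
The same holds for $\wt S$, with an open set $P$ in place of $P_k$. Each compact
subset of $P$ lies in $P_k$ for large $k$.

\begin{Lem}\label{graphs}
For large $k$, every leaf of $B_k$ meets $Q$ in the graph $z=f(w)$ of a holomorphic
function on an open, possibly empty, subset of $P_k$. For $w\in P_k$, the intersection
$I_k(w)$ of $\ov{B_k}$ with the slice is an arc joining the left point to the right
point. If $\tau$ denotes normalized arc length on $I_k(w)$, then $(w,\tau)$ is a
homeomorphism of $\bigcup_{w\in P_k}I_k(w)$ onto $P_k\times[0,1]$.
\end{Lem}

\begin{proof}
A leaf cannot contain an open piece of a slice. Otherwise it would contain the whole
convex intersection of the slice with $D_k$, whose boundary does not lie in
$\Sigma_k$. So $w$ is an open map on the leaf, and almost all slices are transversal to
it. By Lemma~\ref{count}, such a slice meets the leaf at most once, and not at all if
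it misses $\Sigma_k$. In view of (B), the first assertion follows.

In particular the slices over $P_k$ are transversal to all leaves and to $\Sigma_k$.
Hence $w$ is a proper $C^1$ submersion on this part of $\ov{B_k}$ and on its boundary.
Each fibre has two boundary points and, by the proof of Lemma~\ref{count}, contains no
circle. This gives the other assertions.
\end{proof}

\subsection{Convergence of the fillings as sets}
From now on $M=\p U\cap D$.

\begin{Pro}\label{sets}
Every compact subset of $\wt U$ lies in $W_k$ for large $k$. Every point of $\wt M$
is the limit of a sequence $x_k\in B_k$, and all cluster points in $\wt D$ of such
sequences lie in $\wt M$. Their cluster points in $\p\wt D$ lie in $\wt S$. Moreover
$\ov M\setminus M=S$.
\end{Pro}

\begin{proof}
Let $Q$ be a boundary chart centred off $\wt S$. By Lemma~\ref{graphs},
$B_k\cap Q=\emptyset$ for large $k$, which proves the assertion on $\p\wt D$. Looking
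at each slice, we see that $D_k\cap Q$ is contained in $W_k$ if the centre is in
$\wt X$, and is disjoint from $W_k$ otherwise.

Let $\Omega$ be the union over $j$ of the interiors of $\bigcap_{k\ge j}W_k$. It is
pseudoconvex, and contains $\wt D\cap Q$ for every boundary chart centred on
$\wt X\setminus\wt S$. The interior of the intersection of all its translates by deck
transformations has the same two properties. It is therefore the preimage of a
pseudoconvex set containing a one-sided neighbourhood of $X\setminus S$. Hence
$\Omega\supset\wt U$, and $\Omega=\wt U$ by \eqref{inside}. This proves the first
assertion, and shows that cluster points in $\wt D$ lie in $\p\wt U$.

For large $k$, a small ball centred at $x\in\wt M$ lies in $D_k$ and meets $W_k$,
while $x\notin W_k$. So the ball meets $B_k$. Finally, $U$ contains a one-sided
neighbourhood of $X\setminus S$ and misses one of $\p D\setminus X$. This gives
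$\ov M\cap\p D=S$.
\end{proof}

\section{On the convergence of the leaves}

\subsection{Local bounds for the area}

\begin{Pro}\label{area}
Every $x\in\wt D$ has a neighbourhood in which the areas of all leaves of all $B_k$,
$k$ large, are bounded by one constant.
\end{Pro}

\begin{proof}
Through each point of a Stein surface there passes a proper holomorphic disc
\cite{Gl}. Restricting one, we get a holomorphic map $h\colon\ov\Delta\to Z$ with
$h(0)=\pi(x)$ and $h(\p\Delta)\cap\ov D=\emptyset$. Embed $Z$ in some $\C^m$, and let
$R$ be a holomorphic retraction of a neighbourhood onto $Z$. For small $a,b\in\C^m$
put
\[
h_{a,b}(\zeta)=R(h(\zeta)+a+\zeta b).
\]
For $\zeta\ne0$ this is a submersion in $b$. By Sard's theorem, and because $E$ has
zero area, $h_{0,b}$ is transversal to $S$ and avoids $E$ for almost all $b$. Choose
two such values $b_1,b_2$ for which the vectors $h_{0,b_i}'(0)$ are linearly
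independent. Choose tangent vectors $v_i$ of $Z$ at $\pi(x)$ transversal to
$h_{0,b_i}'(0)$.

Lift the two families $h_{sv_i,b_i}$, $s\in\C$ small, to $\wt Z$ through $x$. Their
parameters $s$ define holomorphic functions $s_1,s_2$ near $x$, which form a coordinate
system. By \eqref{conv}, for small $s$ and large $k$ all these discs satisfy the
hypotheses of Lemma~\ref{count} and meet $\Sigma_k$ at most $n$ times, with $n$ fixed.
A given leaf is transversal to almost all of them. So each $s_i$ takes almost every
value at most $n/2$ times on the part of the leaf near $x$. The area of this part is
the sum of the areas of its two projections, counted with multiplicity, and is
therefore bounded.
\end{proof}

The closed subsets of $\wt D$, with local Hausdorff convergence, form a compact
metrizable space. For each $k$ the closures of the leaves of $B_k$ form a subset of
this space. Passing to a subsequence once and for all, we may assume that these subsets
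converge to a set $\cL$. Thus every $T\in\cL$ is the limit of a full sequence of leaves
$L_k\subset B_k$, and every limit of leaves along a subsequence belongs to $\cL$. By
Proposition~\ref{sets}, $\wt M$ is the union of the $T\in\cL$.

Let $L_k\to T$. By Proposition~\ref{area} and Bishop's compactness theorem (see
\cite{Ch}), a subsequence of the currents $[L_k]$ converges to an effective divisor in
$\wt D$ with support $T$. We shall show that this divisor is reduced and smooth.

\subsection{Limit curves reach the totally real part of the boundary}
The next proof adapts the peak function construction of Davie and {\O}ksendal
\cite{DaO}.

\begin{Lem}\label{reach}
Every irreducible component $A$ of a curve $T\in\cL$ meets a boundary chart centred on
$\wt S\setminus\wt E$.
\end{Lem}

\begin{proof}
Suppose not, and let $F$ be the closure of $\pi(A)$ in $\ov D$. By
Proposition~\ref{sets}, $F\cap\p D\subset E$.

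A function $v$, continuous on $\ov D$ and smooth and strictly plurisubharmonic in $D$,
cannot attain its maximum over $F$ at a point $y\in D$. Indeed, take a small coordinate
ball about $y$ on which $v-\eta|\cdot-y|^2$ is plurisubharmonic, with $\eta>0$, and
points $a_j\in A$ with $\pi(a_j)\to y$. Apply the maximum principle on the part of $A$
in the lift of the ball containing $a_j$. For large $j$ this gives a point of $F$ on
the boundary of the ball where $v>v(y)$. Thus the maximum is attained on $E$.

Fix $x\in\pi(A)$. For $q\in E$, the Levi polynomial gives a function $H_q$, holomorphic
on a ball of fixed radius about $q$, with $H_q(q)=0$ and $\Re H_q\ge c|\cdot-q|^2$ on
$\ov D$. Since $T_qS$ is the complex tangent line of $\p D$, we also have
$|H_q|\le C|\cdot-q|^2$ on $S$. Let $\chi_q\ge0$ be a cut-off function supported in the
ball, equal to $1$ on the ball of half the radius. For small $t>0$ put
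\[
g_q=\chi_q\,\Re\frac{t^2}{t^2+H_q}.
\]
The following hold uniformly in $q$ and $t$. We have $g_q\ge0$ on $\ov D$, and
$g_q\ge c'>0$ at the points of $S$ within distance $t$ of $q$. Moreover $g_q(x)=O(t^2)$,
and the Levi form of $g_q$ is $O(t^2)$ on $D$.

As $E$ is compact and has zero area, it is covered by $o(t^{-2})$ balls of radius $t$
with centres $q_i\in E$. Choose $\eps>0$ with $\eps\rho(x)>-c'/2$. For small $t$, the
function $v=\eps\rho-\sum g_{q_i}$ is strictly plurisubharmonic and satisfies
$v\le-c'$ on $E$ and $v(x)>-c'$. This is a contradiction.
\end{proof}

\subsection{Smoothness of the limit curves}

\begin{Pro}\label{smooth}
Each $T\in\cL$ is a smooth complex curve, possibly empty or disconnected. If
$L_k\to T$, the convergence is smooth and of multiplicity one. In a boundary chart, $T$
is the graph of a holomorphic function on an open subset of $P$. Two connected
components of curves in $\cL$ are either equal or disjoint.
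\end{Pro}

\begin{proof}
Consider any limit divisor of the $[L_k]$. In a boundary chart it contains no piece of a
slice, because $\ov M\cap\p D=S$. By Lemma~\ref{graphs} and the continuity of
intersection numbers, it meets each slice at most once, counting multiplicity. So it is
a graph of multiplicity one over an open set, which lies in $P$ by (B). By
Lemma~\ref{reach}, every irreducible component has multiplicity one. Hence
$[L_k]\to[T]$.

Let $x\in T$ be a point of multiplicity $\nu$. Choose functions $b,y$, holomorphic on
all of $\wt Z$, which are coordinates centred at $x$, with the $y$-axis not in the
tangent cone of $T$. In a small bidisc $\Pi$, the curve $T$ is the zero set of a
Weierstrass polynomial of degree $\nu$ in $y$. Its roots are $O(|b|)$, and its
discriminant vanishes only at $b=0$. The order of this zero is therefore at least
$\nu(\nu-1)$. The curves $L_k\cap\Pi$ are given by Weierstrass polynomials converging
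to that of $T$. For large $k$ their discriminants have at least $\nu(\nu-1)$ zeros.
Since $L_k$ is smooth, these zeros count the ramification of $b$ on $L_k\cap\Pi$. The
Riemann--Hurwitz formula gives
\[
\chi(L_k\cap\Pi)\le\nu-\nu(\nu-1)=\nu(2-\nu).
\]
On the other hand, a Jordan curve in $L_k\cap\Pi$ bounds a subdisc of the disc $L_k$,
and this subdisc lies in $\Pi$ by the maximum principle for $b$ and $y$. So all
components of $L_k\cap\Pi$ are discs, and $\chi(L_k\cap\Pi)\ge1$. Hence $\nu=1$, and
the $L_k\cap\Pi$ are graphs converging to $T\cap\Pi$.

Finally, let $L_k\to T$ and $L_k'\to T'$. If $L_k=L_k'$ infinitely often, then $T=T'$.
Otherwise these leaves are eventually disjoint. Isolated intersections of complex curves
persist under perturbation, so $T$ and $T'$ have none. The last assertion follows.
\end{proof}

Thus $\wt M$ is the disjoint union of the connected components of the curves in $\cL$.
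We call them the leaves of $\wt M$.

\begin{Lem}\label{box}
Let $x\in\wt M$, and let $(b,y)$ be coordinates centred at $x$ in which the leaf through
$x$ is locally a graph over $b$. Then near $x$ the set $\wt M$ is a union of disjoint
holomorphic graphs over a fixed disc, each contained in a leaf. Near $x$, the triple
$(\wt D,\wt M,\wt U)$ is homeomorphic to the product of a disc with its trace on
$\{b=0\}$, the graphs corresponding to horizontal discs.
\end{Lem}

\begin{proof}
Fix a closed disc over a neighbourhood of which the leaf through $x$ contains a graph
passing through $x$. Suppose that leaves of $B_{k_j}$, $k_j\to\infty$, pass through
points $x_j\to x$. By Proposition~\ref{smooth}, for large $j$ they contain graphs over
that disc, passing through $x_j$ and close to the given one. Hence the same is true, for
large $k$, at all points of $B_k$ in a fixed neighbourhood of $x$. Passing to the limit
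gives the first assertion.

The graphs form a holomorphic motion of a plane set. It extends to a holomorphic motion
of $\C$ by \cite{Sl2}, and the extension straightens the graphs topologically. Since
$\wt U$ is a union of components of $\wt D\setminus\wt M$, it becomes a product as well.
\end{proof}

\section{On the existence of a Levi-flat hypersurface with prescribed boundary}

It remains to show that the transversal sections of $\wt M$ are arcs. A limit of arcs
can be an arbitrary plane continuum, so we must exclude that the $B_k$ fold back on
themselves.

\subsection{Absence of folding}
Fix a boundary chart $Q$ centred on $\wt S\setminus\wt E$. Order each arc $I_k(w)$ by
the parameter $\tau$ of Lemma~\ref{graphs}.

\begin{Lem}\label{fold}
Let $w_0\in P$, and let $a_k\le b_k\le c_k$ be points of $I_k(w_0)$. Suppose that, along
a subsequence, $a_k\to a$, $c_k\to a$ and $b_k\to b$, where $a,b\in\wt M$. Then $a=b$.
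\end{Lem}

\begin{proof}
We may assume that the leaves through $a_k,b_k,c_k$ converge to
$T^a,T^b,T^c\in\cL$. In $Q$ these leaves are the graphs of functions
$f_k^a,f_k^b,f_k^c$. By Proposition~\ref{smooth}, the components of $T^a\cap Q$ and
$T^c\cap Q$ through $a$ coincide. Let this component be the graph of $f$, and let the
component of $T^b\cap Q$ through $b$ be the graph of $g$. Let $O\subset P$ be the
component containing $w_0$ of the set where both $f$ and $g$ are defined. We claim that
\begin{equation}\label{rado}
f(w)-g(w)\to0\quad\text{as }w\in O\text{ tends to a point of }\p O\cap\Delta_\delta.
\end{equation}
Granting this, extend $f-g$ by zero from $O$ to $\Delta_\delta$. By Rad\'o's theorem the
extension is holomorphic. It vanishes near $-i\delta/2$, so $f=g$ on $O$ and $a=b$.

Suppose that \eqref{rado} fails. Then there are $w_j\in O$ tending to
$w_*\in\p O\cap\Delta_\delta$ with $f(w_j)\to\alpha$, $g(w_j)\to\beta$ and
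$\alpha\ne\beta$. Each of the points $(\alpha,w_*)$ and $(\beta,w_*)$ lies either on the
corresponding graph or on $\wt S$. At least one lies on $\wt S$, since $w_*\notin O$.
Since they are distinct, $w_*\in P$ by (B). Let $s_-,s_+$ be the $z$-coordinates of the
left and right points of $\wt S$ over $w_*$.

The $z$-coordinates of the points of $T^a\cup T^b\cup T^c\cup\wt S$ over $w_*$ form a
finite set $F$. Surround its points by small disjoint closed discs. By
Proposition~\ref{sets} there is a disc $\Delta'\Subset P$ about $w_*$ such that, for
large $k$, all values of $f_k^a,f_k^b,f_k^c$ on $\Delta'$ lie in these discs. We may also
assume that the left and right ends of $I_k(w)$, $w\in\Delta'$, lie in the discs about
$s_-$ and $s_+$ respectively.

Fix $j$ with $w_j\in\Delta'$. For large $k$ the three functions are defined along a fixed
path in $O$ from $w_0$ to $w_j$. Distinct leaves do not meet, so their parameters on the
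arcs $I_k(w)$ keep the order
\[
\tau^a\le\tau^b\le\tau^c.
\]
Now follow the functions along any segment in $\Delta'$ issuing from $w_j$. As long as
they are defined, they keep this order, and they stay in the discs about
$\alpha,\beta,\alpha$ respectively. The leaves are closed in $D_k$. So a function can
cease to be defined only if its parameter tends to $0$ or to $1$, and then its disc must
be the one about $s_-$ or $s_+$ respectively. There are three cases.

If $\alpha=s_-$, then $\beta\ne s_-$. So $\tau^b$ cannot tend to $0$, and $\tau^c$
cannot tend to $1$. As $\tau^b\le\tau^c$, neither tends to an end. Hence $f_k^c$ is
defined on all of $\Delta'$.

If $\alpha=s_+$, the same argument with $\tau^a\le\tau^b$ shows that $f_k^a$ is defined
on all of $\Delta'$.

If $\alpha\ne s_\pm$, then $\beta\in\{s_-,s_+\}$. Neither $\tau^a$ nor $\tau^c$ tends to
an end, and hence neither does $\tau^b$. So $f_k^b$ is defined on all of $\Delta'$.

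In each case we have holomorphic functions on $\Delta'$, with graphs in $\wt D$, whose
values lie in the disc about a point $s\in\{s_-,s_+\}$. Let $u$ be the limit of a
subsequence. Then $u(w_*)\in F$, so $u(w_*)=s$. Also $u(w_j)$ equals $f(w_j)$ or
$g(w_j)$. Thus the subharmonic function $\rho(u(w),w)\le0$ vanishes at $w_*$ and is
negative at $w_j$. This contradicts the maximum principle.
\end{proof}

\begin{Pro}\label{arc}
Let $a\in\wt M\cap Q$. Near $a$, the set $\wt M$ meets the slice through $a$ in an open
arc, and exactly one side of this arc belongs to $\wt U$.
\end{Pro}

\begin{proof}
We work in the slice, which lies over a point $w_0\in P$, and write $I_k=I_k(w_0)$. Let
$K\subset\wt D$ be a closed disc in the slice centred at $a$. We have the following
property:

\smallskip\noindent
$(*)$ for each $\eps>0$ there is $\eta>0$ such that, for large $k$, two points of
$I_k\cap K$ at distance less than $\eta$ bound a subarc of $I_k$ of diameter less than
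$\eps$.
\smallskip

\noindent
Otherwise there would be points $a_k,c_k$ with a common limit in $K$, and points $b_k$
between them at a small fixed distance from that limit. This contradicts
Lemma~\ref{fold}.

Choose $x_k\in I_k$ tending to $a$, and let $J_k$ be the component of $I_k\cap K$
containing $x_k$. It is an arc with ends on $\p K$. By $(*)$, its ends stay apart, and
for large $k$ it contains $I_k\cap K'$, where $K'$ is a fixed open disc about $a$. Also
by $(*)$, for each $\eps$ the number of disjoint subarcs of $J_k$ of diameter at least
$\eps$ is bounded independently of $k$. So the $J_k$ admit equicontinuous
parametrizations, and a subsequence converges uniformly to a path. By $(*)$ once more,
this path has connected fibres. Its image $J$ is therefore an arc with the same ends.
(This is Whyburn's regular convergence \cite{Wh}.) By Proposition~\ref{smooth}, every
point of $\wt M\cap K'$ is a limit of points of $I_k$. Hence $\wt M\cap K'=J\cap K'$.

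By the Schoenflies theorem there is a short path $\gamma\subset K'$ which crosses $J$ at
$a$ and meets it nowhere else. For large $k$ in the subsequence, its intersection number
with $J_k$ is odd, and it meets no other part of $I_k$. So exactly one end of $\gamma$
lies in $W_k$. By \eqref{inside} and Proposition~\ref{sets}, exactly one end lies in
$\wt U$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{precise}]
Consider the points of $\wt M$ at which a transversal section is locally an open arc,
with $\wt U$ on exactly one side. By Lemma~\ref{box}, this property does not depend on
the transversal and is locally constant along each leaf. By Lemma~\ref{reach} and
Proposition~\ref{arc}, it holds at some point of each leaf. So it holds everywhere. Hence
$\wt M$ is a Levi-flat hypersurface, and $\wt U$ lies on exactly one side of it.

Every small holomorphic disc in $\wt M$ lies in a leaf. Otherwise the real parameter of
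the graphs would be a continuous function on the disc with discrete level sets, which is
impossible. The foliation is therefore invariant under deck transformations, and $M$ is a
Levi-flat hypersurface. It is bounded by $S$ by Proposition~\ref{sets}. This proves
Theorem~\ref{main} and Theorem~\ref{precise}(i).

Let $A$ be a leaf of $\wt M$, a component of $T=\lim L_k$. It is closed in $\wt D$ and
satisfies the area bounds of Proposition~\ref{area}. A Jordan curve in $A$ is a limit of
Jordan curves in $L_k$, and these bound subdiscs of $L_k$. Apply the maximum principle to
$\rho$ and to a plurisubharmonic exhaustion of $\wt Z$. It shows that the subdiscs remain
in a compact subset of $\wt D$. There $L_k$ converges smoothly to $T$, so the curve is
contractible in $A$. Thus $A$ is simply connected. It is a disc, since it carries
nonconstant bounded holomorphic functions. This proves (ii). It also shows that the
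fundamental group of the leaf $\pi(A)$ injects into that of $Z$, and indeed into the deck
group $\pi_1(X)$. By the construction in Lemma~\ref{reduction}, it then injects into
$\pi_1(V\cap\ov D)$ for the original domain $D$.

Finally, in some boundary chart $A$ is a graph over a nonempty open set different from
$\Delta_\delta$. Over a boundary point of this set in $\Delta_\delta$, the graph
accumulates on $\wt S$. This completes the proof of (iii).
\end{proof}

\section{On the condition on the fundamental group}

\begin{proof}[Proof of Theorem \ref{alternative}]
Suppose that $S$ bounds no Levi-flat hypersurface. Let $G$ be any enlargement of $X$, and
$G'$ a thin collar of $G$. By Theorem~\ref{main} and Lemma~\ref{criterion}, the
homomorphism $\pi_1(G')\to\pi_1(U(G))$ has nontrivial kernel. By
Theorem~\ref{envelope}, $U(G)$ is the envelope of holomorphy of $G'$. J\"oricke
\cite[Corollary 3]{J} proved that a loop in a domain of a Stein surface which becomes
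contractible in the envelope is homotopic, in the domain, to the boundary of an analytic
disc immersed in the envelope. Since $\pi_1(G')\cong\pi_1(X)$ and $G'$ can be taken
arbitrarily close to $X$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cases}]
(a) The group $\pi_1(\p D)=\pi_1(\ov D)$ is free of rank $g$. Let $X$ be one of the two
handlebodies. Then $\pi_1(X)$ is free of rank $g$ and maps onto $\pi_1(\p D)$. A
surjection between free groups of the same finite rank is injective, so
Theorem~\ref{main} applies.

(b) Take $V=\C^2\setminus A$.

(c) We use a linking argument of Duval and Gayet \cite{DuG}. Let $s<m<t$. The torus
$T\times\{m\}$ divides $\p\B$ into open solid tori $G$ and $G'$. They are enlargements of
solid tori bounded by $T\times\{s\}$ and $T\times\{t\}$ respectively. By \cite{St} (see
also \cite[\S1]{DuG}), the complement in $\B$ of the polynomial hull of $T\times\{m\}$
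has two components. They are pseudoconvex, and one is adjacent to $G$, the other to $G'$.
Hence $U(G)$ and $U(G')$ are disjoint.

Suppose that the cores of $G$ and $G'$ both had finite order, in $\pi_1(U(G)\cup G)$ and
$\pi_1(U(G')\cup G')$ respectively. Then nonzero multiples of them would bound disjoint
chains in $\ov\B$. This is impossible, because their linking number is $\pm1$. By
Lemma~\ref{criterion} and Theorem~\ref{main}, at least one of $T\times\{s\}$ and
$T\times\{t\}$ bounds a Levi-flat hypersurface. Since $s<t$ were arbitrary, (c) follows.
\end{proof}

\begin{Rem}\label{necessary}
Suppose that $S$ bounds a Levi-flat hypersurface $M'$ which cuts off a domain
$\Omega\subset D$ with $\p\Omega=X\cup M'$. Put $G=X\setminus S$, and suppose that
$\Omega\cup G$ retracts onto $G$, as it does when $M'$ is parallel to $X$. Since $\Omega$
is pseudoconvex, it contains $U(G)$. So $\pi_1(G)\to\pi_1(U(G)\cup G)$ is injective. By
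Lemma~\ref{criterion}, condition (ii) holds once an arbitrarily thin neighbourhood
$S\times[0,1)$ of $S$ is removed from $X$.
\end{Rem}

\begin{Exa}\label{cone}
The real quadratic form $\Im zw$ has signature $(2,2)$, so
$S=\p\B\cap\{\Im zw=0\}$ is a smooth unknotted torus. Suppose that it bounds a Levi-flat
hypersurface $M$. The functions $\pm\Im zw+\eps(|z|^2+|w|^2)$ have no local maximum on a
leaf, so $M$ lies in the cone $\B\cap\{\Im zw=0\}$. The complement of the vertex in this
cone is a connected $3$-manifold, in which $M\setminus\{0\}$ is open and closed. Hence $M$
is the whole cone. But a cone over a torus is not a topological manifold. Thus condition
(ii) cannot be omitted from Theorem~\ref{main}, and the exception in
Corollary~\ref{cases}(c) does occur.
\end{Exa}

\end{document}
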